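# Beyond Tracy–Widom: a second critical window for the Sherrington–Kirkpatrick free energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fluctuations of the free energy of the Ising Sherrington–Kirkpatrick model at inverse temperature $\beta=1+t$, up to $t$ of order $N^{-1/6}$. The Tracy–Widom law persists for $t\ll N^{-1/6}$, and this range is sharp. At $t=bN^{-1/6}$ the fluctuations have order $N^{1/6}$ and converge to a new law: the renormalized ground state of an Airy quadratic form plus an infinite-dimensional Gaussian 4-spin interaction. We also prove that the TAP variational formula holds in this regime with an error $O(\log N)$.

## 1. Introduction

Let $W$ be an $N\times N$ GOE matrix, with $\operatorname{Var}W_{ij}=(1+\delta_{ij})/N$ and eigenvalues $\lambda_1\ge\dots\ge\lambda_N$. The free energy of the Sherrington–Kirkpatrick (SK) model is
$$F_N=\log\Big(2^{-N}\sum_{\sigma\in\{\pm1\}^N}e^{H(\sigma)}\Big),\qquad H(x)=\tfrac\beta2x^{\top}Wx,\qquad \beta=1+t .$$

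### Previous results

For spherical spins, Baik and Lee [BL] proved Gaussian fluctuations for $\beta<1$ and Tracy–Widom fluctuations for every $\beta>1$. Landon [L] and Johnstone, Klochkov, Onatski and Pavlyshyn [JKOP] described the transition, which occurs at $t\asymp N^{-1/3}\sqrt{\log N}$.

For Ising spins, the limit is Gaussian for $\beta<1$ by Aizenman, Lebowitz and Ruelle [ALR], and at $\beta=1$ by Du and Huang [DH]. The strongest limit theorem we know of for $\beta>1$ is due to Cheng, Liu, Shao and Xu [CLSX]. They transfer the theorem of [JKOP] to Ising spins and obtain the Tracy–Widom law for
$$N^{-1/3}\sqrt{\log N}\ll t\ll N^{-1/4},$$
by showing that the Ising and spherical partition functions have ratio $1+o(1)$ there.

For fixed $\beta>1$, physicists predict fluctuations of order $N^{1/6}$ [K, PR], in contrast to the spherical $N^{1/3}$. Aronow and Lopatto [AL] proved $cN^{4/15}\le\operatorname{Var}F_N\le CN^{7/15}$. So the Tracy–Widom description must break down somewhere. We find where it does, and what replaces it.

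### Results

Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_1$ point process, the limit of $a_k=N^{2/3}(\lambda_k-2)$. Let $g_{ijkl}$ be standard Gaussians, independent of each other and of $\mathfrak a$. For a sequence $a$ and $\kappa\ge0$, put
$$G(x)=\sum g_{ijkl}x_ix_jx_kx_l,\qquad a[x]=\sum a_kx_k^2,\qquad M_K(a,\kappa)=\max_{x\in S^{K-1}}\{a[x]+\kappa G(x)\}.$$
Let $\gamma^\infty_k=-(3\pi k/2)^{2/3}$.

**Theorem 1 (the limit law).** For every $\kappa\ge0$, the limit
$$X_\kappa=\gamma_1^\infty+\lim_{K\to\infty}\big(M_K(\mathfrak a,\kappa)-\mathbb EM_K(\gamma^\infty,\kappa)\big)$$
exists in probability. The variable $X_0=\mathfrak a_1$ has the Tracy–Widom law $\mathrm{TW}_1$. For $\kappa>0$ and $\lambda\ge1$,
$$\frac{\lambda^3}3-C_\kappa\lambda^2\le\log\mathbb Ee^{\lambda X_\kappa}\le\frac{\lambda^3}3-\frac{\kappa^2\lambda^2}2+C_\kappa\lambda. \tag{1.1}$$
For $\kappa>0$, the law of $X_\kappa$ is neither Gaussian nor an affine image of $\mathrm{TW}_1$, and $X_\kappa$ is not a function of $\mathfrak a$.

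**Theorem 2 (main theorem).** Suppose $t\ge N^{-3/10}$ and $tN^{1/6}\to b\in[0,\infty)$. There are deterministic $c_N$ such that
$$\frac{2(F_N-c_N)}{tN^{1/3}}\ \Longrightarrow\ X_\kappa,\qquad \kappa=\sqrt{2/3}\;b,$$
jointly with $(a_k)\Rightarrow(\mathfrak a_k)$.

Together with [CLSX], this gives the Tracy–Widom law throughout $N^{-1/3}\sqrt{\log N}\ll t\ll N^{-1/6}$. For every $b>0$ that law fails, and the eigenvalues at the edge no longer determine the limit. The variable $tN^{1/6}$ also appears in the heuristic theory of replica symmetry breaking at finite $N$ [ABMM]. We do not compute $c_N$, and we claim nothing when $tN^{1/6}\to\infty$.

The first step of the proof is a sharp form of the Thouless–Anderson–Palmer formula [TAP]. For standard Gaussian $g$,
$$q^{-1}\mathbb E\tanh^2(\beta\sqrt q\,g)=\beta^2-2\beta^4q+O(q^2).$$
Hence the equation $q=\mathbb E\tanh^2(\beta\sqrt q\,g)$ has a solution $q=t+O(t^2)$, which we fix. Let $I_0(m)=\int_0^m\operatorname{artanh}$.

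**Theorem 3.** Let $N^{-3/10}\le t\le BN^{-1/6}$. With probability $1-O(1/N)$,
$$\Big|F_N-\max_{m\in[-1,1]^N,\ |m|^2=Nq}\Big\{H(m)-\sum_iI_0(m_i)+\frac{N\beta^2}4(1-q)^2\Big\}\Big|\le C_B\log N.$$

In this maximum, $H$ separates the top eigenvectors by energies of order $tN^{1/3}$. The quartic term of $I_0$ fluctuates by order $t^2N^{1/2}$. The two scales meet at $t\asymp N^{-1/6}$.

Sections 2 and 3 prove Theorem 3. Sections 4 and 5 show that the eigenvectors far from the edge contribute a deterministic, though divergent, amount. Section 6 replaces the quartic term by $G$ and proves Theorem 2. Section 7 completes Theorem 1.

Throughout, $N^{-3/10}\le t\le BN^{-1/6}$ and $N$ is large. Put $\mu=\sqrt q\log N$, and note that
$$Nq^6\le C,\qquad \beta^2(1-2q)=1+O(q^2).$$
We write $x_{\le j}$ and $x_{>j}$ for coordinate projections.

## 2. Negative moments and determinants

For a centered Gaussian $Z$, write $:\!e^Z\!:\ =e^{Z-\operatorname{Var}Z/2}$. Consider
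$$L=\int_\Omega:\!e^{Z(x)}\!:\nu(dx),$$
where $Z$ is a Gaussian quadratic form and $\Omega$ is bounded.

W.-K. Chen [C, Theorem 1] proved the following. If $f$ is a convex function of a Gaussian vector with all exponential moments finite, then $p\mapsto p^{-1}\log\mathbb Ee^{pf}$ is convex on $\mathbb R$. Applying this to $\log L$ at $p=-4,1,3/2$ gives
$$\|1/L\|_4\le\|L\|_{3/2}^{10}\,\nu(\Omega)^{-11}. \tag{2.1}$$

**Lemma 2.1.** Let $N-2\le n\le N$, and let $Z$ be the restriction of $H$ to $\mathbb R^n$. Let $\nu=\bigotimes\nu_i$, where the $\nu_i$ are either all centered Gaussian laws or all laws of centered $\pm1$ variables. Suppose their variances satisfy $v_i\in[1-\mu^2,1]$ and $\beta^2\sum v_i^2\le N(1+\eta)$, with $\eta\ge0$. If $\Omega\subset\{||x|^2-N|\le2\mu^2N\}$ and $\nu(\Omega)\ge1/N$, then
$$\|1/L\|_4\le N^Ce^{CN\eta^3}.$$

*Proof.* By (2.1), it suffices to show $\mathbb EL^{3/2}\le CNe^{CN\eta^3}$. The argument is a fractional-moment form of Guerra's bound. With $R=\langle x,x'\rangle/N$, the Cameron–Martin formula gives
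$$\mathbb EL^{3/2}=\int_\Omega\nu(dx')\,\mathbb E\Big(\int_\Omega:\!e^{H(x)}\!:e^{N\beta^2R^2/2}\,\nu(dx)\Big)^{1/2}.$$
Fix a small constant $r_0$. We split the inner integral and use subadditivity of the square root.

*The part $|R|>r_0$.* The law of $x$ (in the second case, of the underlying signs) has density at most $e^{o(N)}$ with respect to the standard Gaussian (respectively uniform) law. On $\Omega^2$, $R$ is within $o(1)$ of the cosine of the angle between the two Gaussian (respectively sign) vectors. Under either reference law, this cosine exceeds $r$ in absolute value with probability at most $e^{-N(r^2/2+r^4/12)+o(N)}$. By Jensen's inequality, this part contributes $o(1)$.

*The part $|R|\le r_0$.* Here
$$e^{N\beta^2R^2/2}\le e\sum_re^{N\beta^2(rR-r^2/2)},$$
where $r$ runs over $\mathbb Z/N\cap[-r_0,r_0]$. Drop the restriction to $\Omega$, fix $r$, and put $s=\beta^2|r|$.

Adding an independent $\mathcal N(0,Ns^2/2\beta^2)$ variable to $H$ produces a field whose covariance is at least $s\langle x,\tilde x\rangle$. It also multiplies the half-moment by $e^{-Ns^2/16\beta^2}$. Kahane's inequality [Ka] says that $\mathbb E(\int:\!e^Z\!:)^{1/2}$ decreases when the covariance of $Z$ increases pointwise. So the term indexed by $r$ is at most
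$$e^{1/2}e^{-3Ns^2/16\beta^2}\prod_i\mathbb E\big[\phi_i(g)^{1/2}\phi_i(\pm g)\big],\qquad \phi_i(g)=\int e^{\sqrt s\,xg-sx^2/2}\nu_i(dx).$$
By Hölder's inequality, the $i$th factor is at most $\mathbb E\phi_i^{3/2}$.

Let $\varepsilon_i=\phi_i-1$. The third moment of $\nu_i$ is $O(\mu)$, so the Hermite expansion gives
$$\mathbb E\varepsilon_i^2=\tfrac12s^2v_i^2+O(\mu^2s^3+s^4),\qquad \varepsilon_i=\tfrac12sv_i(g^2-1)+O_{L^4}(s^{3/2}).$$
In particular $\mathbb E\varepsilon_i^3=s^3v_i^3+O(s^{7/2})$. Since $(1+\varepsilon)^{3/2}=1+\frac32\varepsilon+\frac38\varepsilon^2-\frac1{16}\varepsilon^3+O(\varepsilon^4)$, for small $r_0$ we get
$$\log\mathbb E\phi_i^{3/2}\le\tfrac3{16}s^2v_i^2-\tfrac1{20}s^3 .$$
The term indexed by $r$ is therefore at most $C\exp(N\eta s^2-ns^3/20)\le Ce^{CN\eta^3}$. ∎

Write $\det_+A=\det A\cdot1\{A\succeq0\}$.

**Lemma 2.2.** Let $\mathcal W$ be a GOE matrix with off-diagonal variance $s$, and let $D\succ0$. Define $L$ using $Z(\omega)=\frac12\omega^\top\mathcal W\omega$, $\nu=\mathcal N(0,D^{-1})$ and a set $\Omega\subset\{||\omega|^2-\Sigma|\le C_1\}$. Then for every real $z$,
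$$\det{}_+(D+z-\mathcal W)\le L^{-2}\det D\;\exp\big(z\Sigma-s\Sigma^2/2+C_1|z-s\Sigma|\big).$$

*Proof.* If $D+z-\mathcal W\succ0$, then
$$\Big(\frac{\det D}{\det(D+z-\mathcal W)}\Big)^{1/2}=\int:\!e^{Z(\omega)}\!:\exp\Big(-\tfrac12\big(z|\omega|^2-\tfrac s2|\omega|^4\big)\Big)\nu(d\omega).$$
Restrict the integral to $\Omega$, and bound the concave function $w\mapsto zw-sw^2/2$ by its tangent at $\Sigma$. ∎

## 3. Proof of Theorem 3

We use the Kac–Rice formula with a nonnegative weight. This is the area formula for the projection from $\{(\text{disorder},\text{critical point})\}$ to the disorder, and it needs only $C^2$ regularity. Its use for TAP functionals goes back to Bray and Moore [BM]; see also [FMM].

### Setup

Define $I$ by $I(0)=I'(0)=0$ and $1/I''(m)=1-\min(m^2,\mu^2)$. Then $I\le I_0$ on $[-1,1]$, with equality on $[-\mu,\mu]$. Put
$$T(m)=H(m)-\sum I(m_i)+\tfrac{N\beta^2}4(1-q)^2,\qquad \Phi=\max_{\mathcal M_0}T,\qquad \mathcal M_0=\{|m|^2=Nq\}.$$
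Let $m^*$ be a maximizer. We will show
$$\mathbb Ee^{F_N-\Phi}\le N^C,\qquad \mathbb P(\|m^*\|_\infty>\mu)\le N^{-1},\qquad \mathbb E[e^{\Phi-F_N};\|m^*\|_\infty\le\mu]\le N^C. \tag{3.1}$$
When $\|m^*\|_\infty\le\mu$, the maximum in Theorem 3 equals $\Phi$. So (3.1) and Markov's inequality prove the theorem.

Given $m$ and $\sigma$, let
$$y_i=I'(m_i),\quad D=\operatorname{diag}I''(m_i),\quad x=\sigma-m,\quad \nu_y(\sigma)=\prod_i\frac{e^{y_i\sigma_i}}{2\cosh y_i},\quad z_0=\beta^2(1-q).$$
Note that $|m_i|\le|y_i|$ and $|y_i-m_i|\le2\mu^2|m_i|$. The Legendre transform of $I$ dominates $\log\cosh$. Expanding $H(m+x)$ therefore gives
$$2^{-N}e^{H(\sigma)-T(m)}\le\nu_y(\sigma)\exp\Big(\langle\beta Wm-y,x\rangle+H(x)-\tfrac{N\beta^2}4(1-q)^2\Big), \tag{3.2}$$
with equality if $\|m\|_\infty\le\mu$.

Let $\phi$ be the density of $\mathcal N(0,\beta^2q\,\mathrm{Id})$. Let $\pi(m)=\phi(y)\det D$, which is the density of $m$ when $y$ has density $\phi$. Define
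$$Q=\sum(m_i^2-\mu^2)_+,\qquad Q'=\sum\min(m_i^4,\mu^4),\qquad \Delta=\frac{\langle m,y-m\rangle}{Nq}+1-z_0,$$
$$\mathcal E_0=Q+\frac{Q'^3}{N^2}+N\Delta^2,\qquad \mathcal E_\sigma=\mathcal E_0+\frac{\langle y-m,x\rangle^2}{Nq}.$$
For every fixed $C$,
$$\int_{|m|^2\le2Nq}\pi(m)\sum_\sigma\nu_y(\sigma)e^{C\mathcal E_\sigma}\,dm=O(1). \tag{3.3}$$
By Hölder's inequality, we may check the four terms separately.

- We have $Q\le\tilde Q:=\sum m_i^21\{|m_i|>\mu\}$, and $\mathbb E_\pi e^{C\tilde Q}\le(1+N^{-2})^N$.
- By Hoeffding's inequality, $Q'\le4Nq^2$ outside probability $e^{-\sqrt N}$. Also $Q'^3/N^2\le C\log^{12}N$ always.
- The equation for $q$ and Gaussian integration by parts give $\mathbb E_\pi\Delta=O(N^{-10})$. The variables $m_i(y_i-m_i)/q$ have subexponential norm $O(\mu^2)$, and $|\Delta|\le C\mu^2$ on the domain of integration. In that range Bernstein's inequality gives the tail bound $Ce^{-cNs^2/\mu^4}$.
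- Under $\nu_y$, the variable $\langle y-m,x\rangle$ is subgaussian with variance proxy at most $8\mu^4Nq$. Its mean is at most $2\mu^2\tilde Q$ in absolute value, and $\tilde Q\le2Nq$.

### The Kac–Rice integrand

We treat together the sphere $\mathcal M_0$ and the spheres
$$\mathcal M_\sigma=\{m\in\mathcal M_0:\langle m,\sigma-m\rangle=0\}.$$
At a critical point of $T$,
$$\beta Wm=y+zm+\tau\sigma,$$
with $\tau=0$ in the case of $\mathcal M_0$. Minus the Hessian is the compression of $D+z-\beta W$ to the tangent space $\mathcal T$. The compression of $W$ is a GOE matrix independent of $Wm$.

Put $\alpha=z-z_0$. The vector $\beta Wm$ has covariance $\beta^2q(\mathrm{Id}+mm^\top/Nq)$. Its density $p$ at $y+zm+\tau\sigma=y+(z+\tau)m+\tau x$ is
$$p=\frac{\phi(y)}{\sqrt2}\exp\Big(\frac N{\beta^2}\Big[\frac{(\Delta-\alpha-\tau)^2}4-\frac{(z+\tau)^2}2-\frac{(1-q)\tau^2}{2q}\Big]-\frac{\tau\langle y-m,x\rangle}{\beta^2q}\Big).$$
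Here we used $\langle y,m\rangle=Nq(z_0+\Delta)$. On $\mathcal M_\sigma$ we also used $x\perp m$ and $|x|^2=N(1-q)$.

By interlacing, the compression $D_{\mathcal T}$ satisfies $\det D_{\mathcal T}\le\det D$ and
$$\Sigma:=\operatorname{tr}D_{\mathcal T}^{-1}=N(1-q)+Q+O(1),\qquad \operatorname{tr}D_{\mathcal T}^{-2}\le N(1-2q)+2Q+Q'.$$
Apply Lemma 2.2 with $s=\beta^2/N$ and $\Omega=\{||\omega|^2-\Sigma|\le C_1\}$. For large $C_1$, the Berry–Esseen theorem gives $\nu(\Omega)\ge cN^{-1/2}$. Lemma 2.1 applies with $\eta=C(q^2+Q/N+Q'/N)$. We obtain
$$\mathcal D:=\big\|\det{}_+(D+z-\beta W)_{\mathcal T}\big\|_2\le N^C\det D\,\exp\Big(\frac N{\beta^2}\Big[\frac{z^2}2-0.4\,\alpha^2\Big]+C\mathcal E_0\Big).$$

In the product $p\,\mathcal D\,e^{N\tau(1-q)}$, the coefficient of $N/\beta^2$ in the exponent is
$$\tfrac14(\Delta-\alpha-\tau)^2-0.4\,\alpha^2-\alpha\tau-\frac{\tau^2}{2q}.$$
Since $q\to0$, Young's inequality yields
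$$p\,\mathcal D\,e^{N\tau(1-q)}\le N^C\pi(m)\exp\big(-cN(\alpha^2+\tau^2)+C\mathcal E\big), \tag{3.4}$$
where $\mathcal E=\mathcal E_0$ on $\mathcal M_0$ and $\mathcal E=\mathcal E_\sigma$ on $\mathcal M_\sigma$.

The Kac–Rice formula integrates over $m$ and the multipliers, with a Jacobian at most $N$ for the latter. The functions $\log\pi$, $\log\nu_y(\sigma)$ and $\mathcal E$ are $N^3$-Lipschitz on $\{|m|^2\le2Nq\}$. So, at the cost of a factor $N^C$, we may replace each surface integral over $m$ by the volume integral over an $N^{-3}$-neighborhood, and then use (3.3).

### Proof of (3.1)

*First bound.* For each $\sigma$, the maximum of $T$ on $\mathcal M_\sigma$ is at most $\Phi$. Hence
$$e^{F_N-\Phi}\le\sum_\sigma\ \sum_{m\text{ local max on }\mathcal M_\sigma}2^{-N}e^{H(\sigma)-T(m)}.$$
On $\mathcal M_\sigma$, the variable $H(x)$ is independent of $Wm$ and of the Hessian, and it has variance $N\beta^2(1-q)^2/2$. By (3.2), the conditional mean of the summand is at most $\nu_y(\sigma)e^{N\tau(1-q)}$. Now apply (3.4) and (3.3).

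*Second bound.* By (3.4), (3.3) and Cauchy–Schwarz, the expected number of local maxima on $\mathcal M_0$ with $\|m\|_\infty>\mu$ is at most
$$N^C\,\mathbb P_\pi(\|m\|_\infty>\mu/2)^{1/2}\le e^{-c\log^2N}.$$

*Third bound.* Condition on $\beta Wm=y+zm$, where $\|m\|_\infty\le\mu$. Then $x$ is centered under $\nu_y$. By Berry–Esseen, the set $\Omega=\{|\langle m,x\rangle|\le C_1\}$ has $\nu_y$-probability at least $1/N$.

Let $x_\perp$ be the projection of $x$ onto $m^\perp$. Since $|\langle y-m,x\rangle|\le C\mu^2\sqrt qN\le Nq$, on $\Omega$ we have
$$H(x)=H(x_\perp)+O(1+|z|),\qquad |x|^2,\ |x_\perp|^2=N(1-q)+O(1).$$
Equality in (3.2) gives
$$e^{F_N-T(m)}\ge e^{-C(1+|z|)}L_\perp,\qquad L_\perp=\int_\Omega:\!e^{H(x_\perp)}\!:d\nu_y .$$
The variable $L_\perp$ depends only on the compression of $W$ to $m^\perp$, so the conditioning does not affect its law. For unconditioned $W$, it is a conditional expectation of the variable $L$ of Lemma 2.1. By Jensen's inequality, $\|1/L_\perp\|_2\le N^Ce^{C\mathcal E_0}$.

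Apply the Kac–Rice formula with weight $e^{T(m)-F_N}1\{\|m\|_\infty\le\mu\}$. Cauchy–Schwarz, (3.4) and (3.3) complete the proof. ∎

## 4. Localization and rigidity

Call a continuous random function $X$ on a compact set **$\tau$-concentrated** if
$$\mathbb P\big(|\sup(\phi+X)-\mathbb E\sup(\phi+X)|>\tau s\big)\le2e^{-s^2}$$
for all $s>0$ and all deterministic $\phi\not\equiv-\infty$ that are bounded above. We use three standard facts [Le].

- A Gaussian field with variance at most $v$ is $\sqrt{2v}$-concentrated.
- A family of $\Lambda\sqrt N$-Lipschitz functions of a Haar matrix in $SO(N)$ is $C\Lambda$-concentrated.
- A sum of independent $\tau$- and $\tau'$-concentrated functions is $C(\tau+\tau')$-concentrated.

A **profile** is a sequence $\gamma$ with $C_0^{-1}k^{2/3}\le-\gamma_k\le C_0k^{2/3}$, where $C_0$ is a large fixed constant. Given a profile, a sequence $a$ is **$R$-admissible** if $\sup_k|a_k-\gamma_k|\le R$.

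**Lemma 4.1.** Let $X$ be $\tau$-concentrated on $S^{n-1}$, with $\tau\ge1$, and $SO(n)$-invariant in law. Let $j$ be large. Suppose that $-j^{0.6}\le a_1-a_k\le\max(j,k)$ for all $k$, and that $a_1-a_k\ge ck^{2/3}$ for $k>j$. Then with probability at least $1-e^{-j^{1.1}}$, every maximizer of $a[x]+X(x)$ satisfies
$$\sum_{k\le j}(a_1-a_k)x_k^2\le3\tau j^{0.6},\qquad |x_{>j}|^2\le C\tau j^{-1/15}.$$

The hypotheses hold for $R$-admissible $a$ once $j\ge j(R)$.

*Proof.* For $O\in SO(j)$, the law of $\Psi(O)=\max_x\{a[Ox]+X(x)\}$ does not depend on $O$. (If $j>n$, use $SO(n)$.) For each $u$ in a $1/j$-net of the unit sphere in these coordinates, choose $O_u$ with $O_uu=e_1$. By a union bound, outside probability $4(3j)^je^{-j^{1.2}}$ we have
$$\Psi(O_u)-\Psi(\mathrm{Id})\le2\tau j^{0.6}\quad\text{for all }u.$$
Let $x$ be a maximizer, and choose $u$ nearest to the direction of $x_{\le j}$. Testing $\Psi(O_u)$ at $x$ gives
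$$\Psi(O_u)-\Psi(\mathrm{Id})\ge\sum_{k\le j}(a_1-a_k)x_k^2-1/j.$$
This proves the first bound. Applying it with $2j,4j,\dots$ bounds the mass of each dyadic block, and summing gives the second. ∎

Define the profile $\gamma^N$ by requiring that the semicircle law give mass $k/N$ to $[2+N^{-2/3}\gamma_k^N,2]$. Then $\gamma_k^N\to\gamma_k^\infty$ for each $k$.

**Lemma 4.2.** For the rescaled GOE eigenvalues, $\max_k|a_k-\gamma_k^N|$ is tight. Consequently $\sup_k|\mathfrak a_k-\gamma^\infty_k|<\infty$ almost surely.

*Proof.* Let $\mathcal N_k=\#\{i:a_i\ge\gamma^N_k\}$, for $k\le3N/4$. For GUE, $\mathcal N_k$ is distributed as a sum of independent Bernoulli variables. Its mean is $k+O(1)$ by [GT], and its variance is $O(\log(k+1))$ by [Gu, Lemma 2.3]. Hence
$$\mathbb E(\mathcal N_k-k)^4\le C\log^2(k+1).$$
By the Forrester–Rains superposition identity [FR] and interlacing, twice the GUE count can be coupled to lie within $O(1)$ of a sum of two independent GOE counts. So the same bound holds for GOE; this transfer is also used in [JKOP].

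By Markov's inequality, $|\mathcal N_k-k|\le sk^{1/3}$ for all $k\le 3N/4$, outside probability $C/s^4$. The spacing of $\gamma^N$ at index $k$ is $O(k^{-1/3})$, and $a_1$ is tight. This proves the claim for $k\le N/2$, and the symmetry $W\mapsto-W$ gives the rest. ∎

## 5. Stability of the Gaussian problem

Fix $R$, $\kappa_0$ and a profile $\gamma$, and let $0<\kappa\le\kappa_0$. For large $K$, set
$$\theta=K^{-1/40},\qquad \ell=\lceil K^{1/1000}\rceil.$$
An event holds **with overwhelming probability** (w.o.p.) if it fails with probability at most $\exp(-\ell^{1+c})$ for some $c>0$. We may intersect $K^{O(\ell)}$ such events. All constants depend only on $R,\kappa_0,C_0$. W.o.p. the tensor $(g_{ijkl})_{i,j,k,l\le K}$ has norm at most $2K^2$, so $\kappa G$ is $K^3$-Lipschitz on the unit ball. We use this whenever we pass to a fine net.

**Proposition 5.1.** Let $n\ge K$, and let $\mathcal X\subset\{x\in S^{n-1}:|x_{>K}|\le\theta\}$ be nonempty, compact, symmetric and $SO(K)$-invariant. Let $Y$ be an even, $\theta$-concentrated function on $\mathcal X$ that is $SO(K)$-invariant in law and independent of $G|_{\mathbb R^K}$. Then there is a number $c_*$, not depending on $a$ or $R$, such that for each $R$-admissible $a$, w.o.p.
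$$\max_{x\in\mathcal X}\{a[x_{\le K}]+\kappa G(x_{\le K})+Y(x)\}=M_K(a,\kappa)+c_*+O(\ell^{-1/15}).$$

The oscillation of $Y$ can be of order $\theta\sqrt K\gg1$, so a uniform bound does not suffice. We will show that $Y$ barely moves the relevant maximizers.

### 5.1 The law seen from a maximizer

Let $u\in\mathbb R^K$ be a unit vector and $E\perp u$ a subspace. Let $D\succeq0$ vanish on $E^\perp$ and have eigenvalues $D_k>0$ on $E$. Put
$$h(x)=-x^\top Dx+\kappa G(x),\qquad S=\kappa^2\sum_kD_k^{-1}.$$
Let $\mathbb S$ be the unit sphere of $\mathbb Ru\oplus E$. Write its points, up to sign, as $x=\sqrt{1-|\xi|^2}\,u+\xi$ with $\xi\in E$. Set $e=x^\top Dx$ and $g=\kappa G(x)$.

Define a subprobability law $\mathbb P_*$ for $(x,G)$ as follows. The eigencoordinates $\xi_k\sim\mathcal N(0,\kappa^2/D_k^2)$ are independent, and we restrict to $|\xi|^2\le\varepsilon_0$. Given $x$, we condition $G$ on $x$ being critical for $h|_{\mathbb S}$, and we shift the mean of $g$ to $2S$. Any further independent randomness keeps its law.

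**Lemma 5.2.** Let $\varepsilon_0=\varepsilon_0(\kappa_0)$ be small, and suppose $\sum D_k^{-2}\le\varepsilon_0$. Then $(e-S)/\kappa$ has uniformly subgaussian tails under $\mathbb P_*$. Moreover, if $x$ maximizes $h$ on $\mathbb S$, then for every event $\mathcal B$ concerning $x$ and the disorder,
$$\mathbb P(\mathcal B,\ |\xi|^2\le\varepsilon_0)\le C\,\mathbb P_*(\mathcal B)^{1/2}.$$

*Proof.* For real $s$, put $y_k=s\kappa/D_k$. Then
$$\mathbb E_*\exp\big(s(e-S)/\kappa-s^2|\xi|^2\big)\le\prod_k\frac{\exp(-y_k)}{(1-2y_k+2y_k^2)^{1/2}}\le\exp(C\varepsilon_0s^2).$$
So $(e-S)/\kappa$ is subgaussian with variance proxy $O(\varepsilon_0)$.

The value $g$, the tangential gradient of $\kappa G$, and the tangential part of its Euclidean Hessian are independent. The gradient is $\mathcal N(0,4\kappa^2\mathrm{Id})$. At a critical point it equals $2(Dx-ex)$, whose squared norm is $4(|D\xi|^2-e^2)$. Minus the spherical Hessian of $h$ is
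$$2(D_{\mathcal T}+2g-e-\mathcal W),$$
where $\mathcal W$ is a GOE matrix with off-diagonal variance $3\kappa^2$.

A tangent vector has at least half of its squared norm in $E$, so $D_{\mathcal T}\succeq\frac12\min D_k$. Put $\Sigma=S/\kappa^2$. Interlacing gives
$$\det D_{\mathcal T}\le\prod D_k,\qquad |\operatorname{tr}D_{\mathcal T}^{-1}-\Sigma|\le2\sqrt{\varepsilon_0},\qquad \operatorname{tr}D_{\mathcal T}^{-2}\le5\varepsilon_0.$$
Apply Lemma 2.2 with
$$\Omega=\{||\omega|^2-\Sigma|\le1,\ \omega^\top D_{\mathcal T}^{-1}\omega\le1/(6\kappa_0^2)\}.$$
We have $\nu(\Omega)\ge1/2$ and
$$\mathbb EL^2\le\int_\Omega\nu(d\omega)\int\nu(d\omega')\exp\big(\tfrac32\kappa^2\langle\omega,\omega'\rangle^2\big)\le\sqrt2.$$
Thus $\|L^{-2}\|_2\le C$ by (2.1).

Now multiply the density of the gradient, the density of $g$, and the $L^2$ norm of $\det_+$. Use the identity
$$e^2-g^2+2(2g-e)S-3S^2=(e-S)^2-(g-2S)^2.$$
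The product is at most $C$ times the $\mathbb P_*$-density of $(\xi,g)$, times
$$w=\exp\big((e-S)^2/2\kappa^2+|e-S|+2|g-2S|\big).$$
For small $\varepsilon_0$, $\mathbb E_*w^2\le C$. The surface measure is at most $2\,d\xi$. The Kac–Rice formula and two applications of Cauchy–Schwarz finish the proof. ∎

### 5.2 Local estimates

In this subsection and the next, $\mathcal X=S^{K-1}$, and we allow $Y$ to be $C\theta$-concentrated.

For $|\zeta|\le\ell^{0.61}$, let $D$ be diagonal, with $D_k=0$ for $k\le\ell$ and $D_k=\zeta-\gamma_k\asymp k^{2/3}$ for $k>\ell$. Define $h$ and $S$ as above. For $u\in S^{\ell-1}$, let $\mathbb S_u$ be the unit sphere of the span of $u,e_{\ell+1},\dots,e_K$.

Fix $\zeta$ and $u,u_0\in S^{\ell-1}$. Let $x$ maximize $h$ on $\mathbb S_u$, with $\langle x,u\rangle\ge0$. The spherical gradient $\varphi$ of $h$ at $x$ lies in $\mathbb R^\ell\cap u^\perp$. Write a point of $S^{K-1}$, up to sign, as
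$$x'=\rho x+d,\qquad d\perp x,\quad \delta=|d|,\quad \rho=\sqrt{1-\delta^2}.$$
Put $\bar\delta=\delta+\sqrt\theta$ and $\tilde h(x')=h(x')-h(x)-\rho^3\langle\varphi,d\rangle$.

**Lemma 5.3.** W.o.p. we have $|x_{>\ell}|^2\le\ell^{-1/16}$ and $|\varphi|\le\ell^{0.6}$, and the following hold for all $x'$.

(i) $\tilde h(x')\le C\ell^{0.6}\delta^2-\ell^{0.65}|d_{>\ell}|^2+\theta$.

(ii) For each $j\in\{2\ell,4\ell,\dots\}$ with $j\le2K$, there is $x''$ with $\delta(x'')\le2\bar\delta$ and $|\langle x'',u_0-\langle u_0,u\rangle u\rangle|\le\theta$ such that
$$(\tilde h+Y)(x'')\ge(\tilde h+Y)(x')+d_{\le j}^\top Dd_{\le j}-Cj^{0.6}\bar\delta^2 .$$

*Proof.* Lemma 4.1, applied on $\mathbb S_u$, gives the bound on $x_{>\ell}$. By Lemma 5.2, it suffices to prove the rest under $\mathbb P_*$, assuming that bound. Under $\mathbb P_*$, w.o.p.
$$|e-S|,\ |g-2S|,\ |\varphi|\le\ell^{0.6},\qquad |(Dx)_{\le j}|\le j^{0.6}\quad(j\ge\ell).$$
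Condition on such $x,g,\varphi$. Expanding around $x$ gives
$$\tilde h(x')=\delta^2e+(\rho^4-1)g-2\rho\delta^2\langle Dx,d\rangle-d^\top Dd+\tilde G(x'). \tag{5.1}$$
Here $\tilde G$ collects the terms of $\kappa G(\rho x+d)$ of degree at least two in $d$. It is an unconditioned centered Gaussian field with variance $O(\delta^4)$, invariant in law under rotations fixing $x$.

(i) Fix $\delta$. On $\{|d|=\delta\}$, the covariance of $\tilde G$ is
$$\kappa^2[(\rho^2+s)^4-\rho^8-4\rho^6s],\qquad s=\langle d,d'\rangle.$$
This is convex in $s$. So the increments of $\tilde G$ are dominated by those of $2\kappa\sqrt{1-\rho^6}\langle\mathbf g,d\rangle$, with $\mathbf g$ standard Gaussian.

Put $D_k'=D_k-\ell^{0.65}$ for $k>\ell$. Apply the Sudakov–Fernique inequality, and then maximize freely over each $d_k$ with $k>\ell$. The expected maximum of $\tilde h+\ell^{0.65}|d_{>\ell}|^2$ on $\{|d|=\delta\}$ is at most
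$$\delta^2e+(\rho^4-1)g+\rho^2\delta^4\sum_{k>\ell}\frac{D_k^2x_k^2}{D_k'}+(1-\rho^6)\sum_{k>\ell}\frac{\kappa^2}{D_k'}+C\delta^2\sqrt\ell .$$
Since $1/D_k'-1/D_k\le2\ell^{0.65}D_k^{-2}$, both sums equal $S+O(\ell^{0.6})$. The coefficient of $S$ vanishes:
$$\delta^2+2(\rho^4-1)+\rho^2\delta^4+1-\rho^6=0.$$
So the expected maximum is at most $C\ell^{0.6}\delta^2$. Gaussian concentration and a $K^{-10}$-grid of angles give (i).

(ii) Let $E_j=\mathbb R^{\min(j,K)}\cap x^\perp$, and split $d=d_1+d_2$ with $d_1\in E_j$ and $d_2\perp E_j$. Then $(d_2)_{\le j}=\alpha x_{\le j}$ with $|\alpha|\le2\delta$. The bound on $(Dx)_{\le j}$ and (5.1) give
$$d_{\le j}^\top Dd_{\le j}=d_1^\top Dd_1+O(j^{0.6}\delta^2),\qquad \tilde h+Y=Z-d_1^\top Dd_1+O(j^{0.6}\delta^2),$$
where
$$Z=\delta^2e+(\rho^4-1)g-2\rho\delta^2\langle Dx,d_2\rangle-d_2^\top Dd_2+\tilde G+Y.$$
The law of $Z$ is $SO(E_j)$-invariant.

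For $r\in\{\sqrt\theta,2\sqrt\theta,\dots\}$ with $r\le4$, and for unit $w\in E_j$, let
$$Z^*(r,w)=\max\{Z(x'):\delta\le r,\ |d_1-|d_1|w|\le1/K\}.$$
Its mean does not depend on $w$, and it is subgaussian at scale $Cr^2$.

Fix a unit $w_0\in\mathbb R^\ell$ orthogonal to $u$ and $u_0$. A $1/K$-net of directions $w$ has at most $(3K)^j$ points. So w.o.p., for all $j$, $r$ and net points $w$,
$$Z^*(r,w_0)\ge Z^*(r,w)-Cj^{0.6}r^2.$$
Given $x'$, choose $r\in[\bar\delta,2\bar\delta]$ and $w$ nearest to the direction of $d_1$. Let $x''$ attain $Z^*(r,w_0)$. Since $Dw_0=0$, the term $d_1^\top Dd_1$ at $x''$ is at most $\theta$. Hence $x''$ has all the required properties. ∎

### 5.3 Proposition 5.1 for the sphere

Define
$$U(u,\zeta)=\max_{\mathbb S_u}h,\qquad V(u,\zeta)=\max_{\mathbb S_u}(h+Y)-U(u,\zeta),$$
$$\mathcal V(u_0,\zeta)=\max_{u\in S^{\ell-1}}\{V(u,\zeta)-|u-u_0|^2\}.$$

**Step 1: regularity of $U$.** In the setting of Lemma 5.3, let $x'\in\mathbb S_{u'}$ and $\epsilon=|u'-u|$. Since $d\perp x$, we have $|\langle d,u\rangle|\le|d_{>\ell}|$. Also $|\langle\varphi,u'\rangle|\le\ell^{0.6}\epsilon$ and $|\langle x',u'\rangle-|x_{\le\ell}||\le2\delta+\epsilon$. Therefore
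$$\delta^2\le\epsilon^2+2|d_{>\ell}|^2,\qquad \big|\rho^3\langle\varphi,d\rangle-|x_{\le\ell}|\langle\varphi,u'\rangle\big|\le C\ell^{0.6}\epsilon(\delta+\epsilon). \tag{5.2}$$
Combining this with (i),
$$h(x')\le h(x)+|x_{\le\ell}|\langle\varphi,u'\rangle+C\ell^{0.6}\epsilon^2-\delta^2+\theta. \tag{5.3}$$
Using $K^{-10}$-nets in $u$ and $\zeta$, we get w.o.p., for all $u,u',\zeta$,
$$|U(u,\zeta)-U(u',\zeta)|\le\ell|u-u'|+2\theta. \tag{5.4}$$

**Step 2: the two maximizers are close at the optimum of $\mathcal V$.** Fix $u_0$ and $\zeta$, and suppress $\zeta$. Assume the conclusions of Lemma 5.3 at every point of a $K^{-10}$-net. Let $u'$ attain $\mathcal V(u_0)$. Let $u$ be the nearest net point, with base point $x$. Let $x'$ maximize $h+Y$ on $\mathbb S_{u'}$. Then
$$V(u')\le(\tilde h+Y)(x')+\theta .$$

Take $x''$ from (ii), and let $u''$ be the direction of $x''_{\le\ell}$ (arbitrary if this vector vanishes). Then $|u''-u|\le C\bar\delta$. By (5.2) and (5.3),
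$$V(u'')\ge(\tilde h+Y)(x'')-C\ell^{0.6}\bar\delta^2 .$$
The orthogonality in (ii) removes the linear term from the penalty, so
$$|u''-u_0|^2\le|u'-u_0|^2+C\bar\delta^2.$$
Optimality of $u'$ now forces $d_{\le j}^\top Dd_{\le j}\le Cj^{0.6}\bar\delta^2$ for every dyadic $j$. Summing over dyadic blocks gives $|d_{>\ell}|^2\le C\ell^{-1/15}\bar\delta^2$. With (5.2), this yields $\delta^2\le\theta$.

By (5.3), every maximizer of $h$ on $\mathbb S_{u'}$ is also within $C\sqrt\theta$ of $\pm x$. Hence it is within $C\sqrt\theta$ of $\pm x'$.

**Step 3: $\mathcal V$ is nearly constant.** Regard $\mathcal V$ as a function of the Gaussian coefficients and of $\zeta$. It is always $C$-Lipschitz. On the event of Step 2, keep $u'$ and $x'$ as competitors and differentiate the maximum $U(u')$. This bounds every unit directional derivative of $\mathcal V$ below by $-C\sqrt\theta$. So on that event the gradient has norm at most $C\sqrt\theta$ wherever it exists.

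Given $G$, the variable $\mathcal V$ has the form $\sup(\phi+Y)$, so it concentrates about $\mathbb E_Y\mathcal V$ at scale $C\theta$. Apply the Gaussian inequality $\|f-\mathbb Ef\|_p\le C\sqrt p\,\|\nabla f\|_p$ to $f=\mathbb E_Y\mathcal V$, with $p=\ell^{1+c'}$ and $c'$ small. The exceptional event contributes less than $\sqrt\theta$ to $\|\nabla f\|_p$. Hence $|\mathcal V-\mathbb E\mathcal V|\le\ell\sqrt\theta$ w.o.p.

By rotational invariance, $\mathbb E\mathcal V$ does not depend on $u_0$. It is $C\sqrt\theta$-Lipschitz in $\zeta$. Put $c_*=\mathbb E\mathcal V(e_1,0)$. Since $\mathcal V$ is $C$-Lipschitz in $(u_0,\zeta)$, a net gives, w.o.p.,
$$|\mathcal V(u_0,\zeta)-c_*|\le\eta:=C\ell\sqrt\theta\quad\text{for all }u_0,\zeta .$$
Two consequences follow:

- $V\le c_*+\eta$ everywhere.
- For each $(u_0,\zeta)$ there is $u$ with $V(u,\zeta)\ge c_*-\eta$ and $|u-u_0|^2\le2\eta$.

**Step 4: conclusion.** By Lemma 4.1, replacing $a_k$ by $\gamma_k$ for $k>\ell$ changes both maxima in the proposition by $O(\ell^{-1/15})$. After this replacement, on $\mathbb S_u$ we have
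$$a[x]+\kappa G(x)=\zeta+h(x),\qquad \zeta=a[u].$$
Again by Lemma 4.1, both global maximizers have $|\zeta|\le C\ell^{0.6}$.

The first consequence in Step 3 gives the upper bound. For the lower bound, apply the second at the pair $(u_0,a[u_0])$ belonging to the maximizer of $M_K$. Then use (5.4) and $|a[u]-a[u_0]|\le\ell|u-u_0|$. The total error is $O(\ell\sqrt\eta)=O(\ell^{3/2}\theta^{1/4})=o(\ell^{-1/15})$. ∎

### 5.4 Proposition 5.1 in general

Cover $\mathcal X$ by $O(K^4)$ nonempty slices, on each of which $|x_{\le K}|$ is within $K^{-4}$ of a value $r$ with $0\le1-r^2\le\theta^2$. For $\hat x\in S^{K-1}$, let $Y_r(\hat x)$ be the maximum of $Y$ over the points of the slice for which $x_{\le K}$ has direction $\hat x$. Apply the sphere case to $r^2\kappa$ and $r^{-2}Y_r$. W.o.p., the maximum over each slice equals
$$r^2M_K(a,r^2\kappa)+c_r+O(\ell^{-1/15}).$$

Let $G'$ be an independent copy of $G$. Let $M''$ be $M_K(a,\kappa)$ computed with the field $r^2G+\sqrt{1-r^4}\,G'$. The sphere case also gives
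$$M''=M_K(a,r^2\kappa)+c_r'+O(\ell^{-1/15}).$$
This field is obtained from $G$ by a rotation through an angle $O(\theta)$. Along the rotation, the velocity is a standard Gaussian tensor independent of the position. Hence $\|M''-M_K(a,\kappa)\|_p\le C\theta\sqrt p$, and the difference is at most $\ell\theta$ w.o.p.

Finally, $|M_K(a,\kappa)-\mathbb EM_K(\gamma,\kappa)|\le\ell$ w.o.p., so the factor $r^2$ only changes the constant, up to an error $\ell\theta^2$. Each slice therefore has maximum $M_K(a,\kappa)+c_r''+O(\ell^{-1/15})$. Take $c_*=\max_rc_r''$. ∎

**Corollary 5.4.** Let $\hat M_n(a)=M_n(a,\kappa)-\mathbb EM_n(\gamma,\kappa)$. As $K\to\infty$, $\hat M_n(a)-\hat M_K(a)\to0$ in probability. The convergence is uniform in $n\ge K$, in $\kappa\le\kappa_0$, in the profile, and in $R$-admissible $a$.

*Proof.* By Lemma 4.1, we may restrict to $|x_{>K}|\le K^{-1/31}$ and replace $a_k$ by $\gamma_k$ for $k>K$. Apply Proposition 5.1 to
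$$Y(x)=\gamma[x_{>K}]+\kappa\big(G(x)-G(x_{\le K})\big),$$
whose variance is at most $4\kappa^2K^{-2/31}$. This gives $M_n-M_K-c_*\to0$ in probability. Take $a=\gamma$. Both maxima have variance at most $\kappa^2$, so $c_*=\mathbb EM_n(\gamma,\kappa)-\mathbb EM_K(\gamma,\kappa)+o(1)$. The case $\kappa=0$ is trivial. ∎

With Lemma 4.2, this proves that $X_\kappa$ exists.

## 6. Proof of Theorem 2

Write $W=O\operatorname{diag}(\lambda_k)O^\top$, with $O$ Haar distributed on $SO(N)$ and independent of the eigenvalues. Substituting $m=\sqrt{Nq}\,Ox$ in $T$ gives
$$\Phi=\text{const}+\tfrac12\beta qN^{1/3}\Psi,\qquad \Psi=\max_{|x|=1}\{a[x]-\kappa_Nf(Ox)\}, \tag{6.1}$$
where
$$\kappa_N=\sqrt{2/3}\,\frac{qN^{1/6}}\beta\to\kappa,\qquad f(v)=\frac1{\sqrt{24N}}\sum_i\psi(\sqrt Nv_i),\qquad \psi(s)=\frac{12}{q^2}\Big(I(\sqrt q\,s)-\frac{qs^2}2\Big).$$
We have $\psi''(s)=12\bar s^2/(1-q\bar s^2)$ with $\bar s=\min(|s|,\log N)$. Thus $\psi$ approximates $s^4$, $\nabla f(0)=0$, and $\nabla f$ is $C\sqrt N\log^2N$-Lipschitz.

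Let $\bar f$ be the mean of $f$ on the sphere. Set $K=\lceil N^{1/1000}\rceil$, $n=\lceil\sqrt N\rceil$, and
$$\mathcal X=\{x\in S^{N-1}:|x_{>K}|\le K^{-1/31},\ |x_{>n}|\le n^{-1/31}\}.$$
Write $x_{\le K}=r\hat x$ with $r\ge0$ and $|\hat x|=1$.

**Lemma 6.1.** We can couple $O$ with an independent pair $(O_0,G)$, where $O_0$ is Haar distributed, so that
$$\sup_{x\in\mathcal X}\big|f(Ox)+G(x_{\le K})-f(O_0x)+r^4\big(f(O_0\hat x)-\bar f\big)\big|\to0\quad\text{in }L^1.$$

*Proof.* We construct a measure-preserving flow, as in Hamiltonian Monte Carlo, that exchanges the quartic tensor of the top eigenvectors with a Gaussian tensor.

The polynomial
$$P(v)=\frac{N^{3/2}}{\sqrt{24}}\Big(\sum v_i^4-\frac{3|v|^4}{N+2}\Big)$$
is harmonic. Let $\mathsf P(O)$ be the symmetric 4-tensor on $\mathbb R^K$ with $\langle\mathsf P(O),w^{\otimes4}\rangle=P(Ow)$.

Let $L_{ij}$, $i<j$, generate left multiplication by rotations of the $(i,j)$-plane. Give $SO(N)$ the metric in which these fields are orthonormal. Then $\sum L_{ij}^2\mathsf P=-4(N+2)\mathsf P$. With $v=Ox$ and $v'=Ow$,
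$$\Gamma(x,w):=\sum_{i<j}L_{ij}[f(Ox)]\,L_{ij}[P(Ow)]=\langle x,w\rangle\langle\nabla f(v),\nabla P(v')\rangle-\langle v,\nabla P(v')\rangle\langle v',\nabla f(v)\rangle .$$
We need two estimates:
$$\mathbb E\sup_{x\in\mathcal X}\Big|\frac{\Gamma(x,w)}{4(N+2)}-\langle x,w\rangle^4\Big|\le N^{-1/70}\quad\text{for each }w\in S^{K-1}, \tag{6.2}$$
$$\mathbb E\sup_{w\in S^{K-1}}|f(Ow)-\bar f-P(Ow)|\to0. \tag{6.3}$$

*Proof of (6.2).* The radial part of $\nabla P$ cancels in $\Gamma$. Also
$$|\psi'(s)-4s^3|\le Cq|s|^5+C|s|^31\{|s|>\log N\}.$$
So we may replace $\nabla P(v')$ by $\nabla f(v')$, at a cost $O(q\log^2N)$. The resulting expression, divided by $4(N+2)$, is $C\log^4N$-Lipschitz in $(x,O)$.

Fix $x$ and put $\rho=\langle x,w\rangle$. By Gram–Schmidt, $(\sqrt Nv,\sqrt Nv')$ can be coupled within distance $O(1)$, in every $L^p$, with two standard Gaussian vectors of correlation $\rho$. For scalar Gaussians of correlation $\rho$, $\mathbb Eg^3g'^3=9\rho+6\rho^3$ and $\mathbb Eg\,g'^3=3\rho$. So the mean of our expression is
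$$\tfrac16\big[\rho(9\rho+6\rho^3)-9\rho^2\big]+O(N^{-1/7})=\rho^4+O(N^{-1/7}).$$
A deviation $N^{-1/5}$ from the mean has probability at most $2\exp(-cN^{3/5}/\log^8N)$. This permits a union bound over a $1/N$-net of $S^{n-1}$. Every point of $\mathcal X$ is within $3N^{-1/62}$ of that net, and (6.2) follows.

*Proof of (6.3).* Define $\psi_0$ by $\psi_0(0)=\psi_0'(0)=0$ and $\psi_0''=12\bar s^2$. The contribution of $\psi-\psi_0$ to $f$ is $Cq\sqrt N\log^4N$-Lipschitz. By concentration and a net, its centered supremum over $w$ is $O(q\log^4N\sqrt{K\log N})$ in $L^1$. Next,
$$0\le\sum_i\big(N^2v_i^4-\psi_0(\sqrt Nv_i)\big)\le16\operatorname{dist}\big(\sqrt Nv,[-\tfrac12\log N,\tfrac12\log N]^N\big)^4 .$$
This distance is $\sqrt N$-Lipschitz in $v$ and has mean $o(1)$. Its supremum over $v=Ow$ is therefore $O(\sqrt{K\log N})$ in $L^4$. The resulting contribution is $O(N^{-1/2}K^2\log^2N)$. Since $P$ has mean zero, (6.3) follows.

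*The flow.* Let $\mathsf h_0$ be a standard Gaussian symmetric 4-tensor on $\mathbb R^K$, independent of a Haar matrix $O_0$. Solve
$$\dot O=\frac{\nabla_O\langle\mathsf h,\mathsf P(O)\rangle}{4(N+2)},\qquad \dot{\mathsf h}=-\mathsf P(O).$$
The divergence of this field with respect to Haar $\otimes$ Gaussian measure is $-\langle\mathsf h,\mathsf P\rangle+\langle\mathsf h,\mathsf P\rangle=0$. So the flow preserves that measure.

By polarization, $\mathsf h$ is a linear combination of $O(K^4)$ fixed tensors $w^{\otimes4}$, with coefficients of size $O(1)$ in $L^1$. By stationarity and (6.2),
$$f(O_sx)-f(O_0x)=\int_0^s\langle\mathsf h_{s'},x_{\le K}^{\otimes4}\rangle\,ds'+O_{L^1}(K^4N^{-1/70}), \tag{6.4}$$
uniformly in $x\in\mathcal X$ and $s\le\pi/2$.

Take $x\in S^{K-1}$ and use (6.3). In the norm $\sup_{|w|=1}|\langle\cdot,w^{\otimes4}\rangle|$, we get
$$\mathsf P(O_s)=\mathsf P(O_0)+\int_0^s\mathsf h+o_{L^1}(1),\qquad \mathsf h_s=\mathsf h_0-\int_0^s\mathsf P.$$
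These are the equations of a harmonic oscillator, up to a small error. Gronwall's lemma gives
$$\int_0^{\pi/2}\mathsf h=\mathsf h_0-\mathsf P(O_0)+o_{L^1}(1).$$
Insert this in (6.4) and use (6.3) once more. The lemma follows with $O=O_{\pi/2}$ and $G(x)=-\langle\mathsf h_0,x^{\otimes4}\rangle$ on $\mathbb R^K$. ∎

We now finish the proof of Theorem 2. By Lemma 4.2, we may condition on eigenvalues that are $R$-admissible for $\gamma^N$, and let $R\to\infty$ at the end.

The function $x\mapsto\kappa_Nf(Ox)$ is $C\log^2N$-concentrated and rotation invariant in law. By Lemma 4.1, we may restrict the maximum $\Psi$ to $\mathcal X$ and replace $a_k$ by $\gamma_k^N$ for $k>K$, at a cost $o_{\mathbb P}(1)$. Lemma 6.1 then puts $\Psi$ in the form of Proposition 5.1, with
$$Y(x)=\gamma^N[x_{>K}]-\kappa_Nf(O_0x)+\kappa_Nr^4\big(f(O_0\hat x)-\bar f\big).$$
This function is even and $SO(K)$-invariant in law. Its gradient in $O_0$ is
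$$-\kappa_N\big[\nabla f(O_0x)x^\top-r^4\nabla f(O_0\hat x)\hat x^\top\big],$$
of norm $O(\sqrt NK^{-1/31}\log^2N)$. So $Y$ is $K^{-1/40}$-concentrated, and the proposition gives
$$\Psi=\hat M_K(a)+\text{const}+o_{\mathbb P}(1),$$
where $\hat M_K$ is formed with $\gamma^N$ and $\kappa_N$.

By Corollary 5.4, $\hat M_K(a)$ is close in probability to $\hat M_{K_0}(a)$ for a large fixed $K_0$, uniformly in $N$. As $N\to\infty$, the latter converges in law to $M_{K_0}(\mathfrak a,\kappa)-\mathbb EM_{K_0}(\gamma^\infty,\kappa)$, jointly with the top eigenvalues. Letting $K_0\to\infty$ gives $\Psi-\text{const}\Rightarrow X_\kappa$.

Finally, $\beta q/t\to1$, and $F_N-\Phi=O_{\mathbb P}(\log N)=o_{\mathbb P}(tN^{1/3})$ by (3.1). Theorem 2 follows from (6.1). ∎

## 7. Properties of the limit law

It remains to prove the statements of Theorem 1 for $\kappa>0$. Let $a^n$ be the rescaled eigenvalues of an $n\times n$ GOE matrix independent of $G$. By Corollary 5.4,
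$$M_n(a^n,\kappa)-\mathbb EM_n(\gamma^n,\kappa)+\gamma_1^\infty\Rightarrow X_\kappa. \tag{7.1}$$

**The centering.** Compare a monotone sum with the Stieltjes transform of the semicircle law. For $s\ge1$ and $n\ge n(s)$,
$$\sum_{k\ge2}\frac1{s-\gamma_k^n}=n^{1/3}-\sqrt s+O(1). \tag{7.2}$$

Let $\gamma^{n,s}=(s,\gamma_2^n,\dots,\gamma_n^n)$ with $s$ large. By Lemma 4.1 with $j=\lceil s^{3/2}\rceil$, the maximizer for $\gamma^{n,s}$ has $|x_{>1}|^2\le Cs^{-0.1}$ with probability at least $0.9$. Apply Lemma 5.2 with $u=e_1$ and $D_k=s-\gamma^n_k$, for which $\sum D_k^{-2}\le Cs^{-1/2}$. It shows that $h(x)=g-e=S+O(1)$ with probability at least $1/2$. By Gaussian concentration,
$$\mathbb EM_n(\gamma^{n,s},\kappa)=s+\kappa^2(n^{1/3}-\sqrt s)+O(1). \tag{7.3}$$
Fixing one value of $s$ gives $\mathbb EM_n(\gamma^n,\kappa)=\kappa^2n^{1/3}+O(1)$.

**Upper bound in (1.1).** The variable $M_n(a^n,\kappa)+2n^{2/3}$ is distributed as the maximum of a centered Gaussian field on $S^{n-1}$ with covariance
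$$\xi(\rho)=2n^{1/3}\rho^2+\kappa^2\rho^4,\qquad \rho=\langle x,x'\rangle.$$
Add an independent $\mathcal N(0,\xi'(1)-\xi(1))$ variable. By convexity, the new covariance is at least $\xi'(1)\rho$, with equality at $\rho=1$. By Slepian's lemma, the new maximum is stochastically dominated by $\sqrt{\xi'(1)}\,|\mathbf g|$, where $\mathbf g\sim\mathcal N(0,\mathrm{Id}_n)$.

For $\tau=O(n^{1/6})$, Laplace's method gives
$$\log\mathbb Ee^{\tau|\mathbf g|}=\tau\sqrt n+\frac{\tau^2}4+\frac{\tau^3}{24\sqrt n}+o(1).$$
Take $\tau=2\lambda\sqrt{n^{1/3}+\kappa^2}$ and subtract $\frac12\lambda^2(2n^{1/3}+3\kappa^2)$. We obtain
$$\log\mathbb Ee^{\lambda(M_n(a^n,\kappa)-\kappa^2n^{1/3})}\le\frac{\lambda^3}3-\frac{\kappa^2\lambda^2}2-\frac{\kappa^4\lambda}4+o(1).$$
The upper bound follows from (7.1), the centering estimate and Fatou's lemma.

**Lower bound in (1.1).** Choose $R\ge1$ so that $a^n$ is $R$-admissible with probability at least $1/2$. Translate this set of configurations by $s$ in the first coordinate. At an intermediate shift $s'$, the logarithmic derivative of the GOE eigenvalue density is
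$$\sum_{k\ge2}\frac1{a_1+s'-a_k}-n^{1/3}+o(1)\ge-\sqrt{s'}-C,$$
by (7.2). So the translated set has probability at least $\frac12\exp(-\frac23s^{3/2}-Cs)$.

On the translated set, $M_n(a^n,\kappa)\ge M_n(\gamma^{n,s},\kappa)-C$. By (7.3) and (7.1), for large $s$,
$$\mathbb P(X_\kappa\ge s-C\sqrt s)\ge\exp(-\tfrac23s^{3/2}-Cs).$$
Taking $s=\lambda^2$ proves the lower bound for large $\lambda$. Enlarging $C_\kappa$ covers all $\lambda\ge1$.

**The law is not Tracy–Widom or Gaussian.** The known tails of $\mathrm{TW}_1$ [BBD] give, as $\lambda\to+\infty$,
$$\log\mathbb Ee^{\lambda\mathrm{TW}_1}=\lambda^3/3+O(\log\lambda),\qquad \log\mathbb Ee^{-\lambda\mathrm{TW}_1}=O(\lambda^{3/2}).$$
Suppose $X_\kappa$ had the law of $\alpha\mathrm{TW}_1+c$. The cubic term in (1.1) would force $\alpha=1$. The term $-\kappa^2\lambda^2/2$ then gives a contradiction. The cubic term also excludes Gaussian laws.

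**The limit is not a function of $\mathfrak a$.** Condition on $\mathfrak a$, and let $x$ be the maximizer in $M_K(\mathfrak a,\kappa)$. By Gaussian integration by parts and Lemma 4.1, there is $j=j(\mathfrak a)$ such that for all $K\ge j$,
$$\mathbb E_G\Big[\hat M_K(\mathfrak a)\sum_{i,k\le j}g_{iikk}\Big]=\kappa\,\mathbb E_G|x_{\le j}|^4\ge\kappa/2 .$$
Gaussian concentration provides uniform integrability, so the inequality passes to the limit. Thus $X_\kappa$ has positive conditional variance given $\mathfrak a$. This completes the proof of Theorem 1. ∎
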